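\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{pr}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{co}{Corollary}
\newtheorem{de}{Definition}
\newtheorem{theo}{Theorem}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\Sph{\mathbb{S}}

\begin{document}
\title{From the Euler class of the dyadic circle to the mod 2 cohomology ring of Neretin's group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\small
\begin{center}
{\bf Abstract}
\end{center}
We show that Neretin's group $N$ of spheromorphisms of the dyadic tree has the homology of the free infinite loop space on an explicit suspension, and we prove a parallel statement for its continuous cohomology. It follows that $H_2(N,\Z)=\Z/2\Z$. Hence Kapoudjian's Euler extension is the universal central extension of $N$, and his Euler and Virasoro classes are equal. We determine the mod 2 cohomology of $N$ in all degrees, both as an abstract and as a locally compact group, and show that $H_3(N,\Z)$ is an elementary abelian 2-group of rank $2^{\aleph_0}$. The infinite loop space model and the computation of the Schur multiplier extend to the Neretin groups of all regular trees.\\

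\normalsize

Neretin's group $N$ consists of the homeomorphisms of the boundary of the dyadic tree ${\cal T}_2$ which are piecewise tree isomorphisms. It was introduced as a combinatorial counterpart of the diffeomorphism group of the circle (\cite{ne}). Our purpose is to compute its cohomology.\\

In \cite{kap}, Theorem 3, Kapoudjian uses an action of $N$ on a tower of moduli spaces of real stable curves to construct a non-zero ``Euler class'' $Eu\in H^2(N,\F_2)$. In \cite{kap2} he obtains a non-zero ``Virasoro class'' $Gv$ from the signature of permutations of vertices. He expects the two classes to differ, and leaves the question open (\cite{kap}, \S3.6).

Since then, Szymik and Wahl (\cite{sw}) have identified the homology of the Higman-Thompson groups with that of infinite loop spaces; see also \cite{del}. Li (\cite{li}) has done the same for a large class of topological full groups. For the groups attached to a self-similar group $G$, Miller and Steinberg (\cite{ms}) have placed the homology of Li's spectrum in a long exact sequence with an operator $1-\Phi$ on $H_*(G)$. For $N$, the relevant group $G$ is the full automorphism group $W$ of the rooted tree, deprived of its topology, and the homology of that group is not known. On the locally compact side, $N$ is of type $F_\infty$ (Sauer-Thumann, \cite{st}), and its real continuous cohomology vanishes (Bonn-Sauer, \cite{bs}). We know of no earlier determination of the Schur multiplier of $N$, nor of its mod 2 cohomology in any degree $\geq 2$.\\

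Let $\sigma:W\to W$ be the morphism which places a copy of a given automorphism on each subtree hanging off a fixed ray. Our main result (Theorem 1) is an integral homology equivalence
$$BN\longrightarrow \Omega^\infty\Sigma^\infty\left(S^1\wedge BW/B\sigma(W)\right),$$
together with an analogous formula for the continuous cohomology, which involves only finite groups. Both statements have versions for trees of any degree. The consequences for $N$ are the following.

-- Its Schur multiplier is $\Z/2\Z$, as is that of every Neretin group (Theorem 2). So $Eu=Gv$, and this class defines the universal central extension. It vanishes on the whole of $Aut({\cal T}_2)$ (Corollary 1); for $PGL(2,\Q_2)$ this is Theorem 5 of \cite{kap}.

-- The ring $H^*_c(N,\F_2)$ is exterior, with one generator in degree 2 and a countable infinity of generators in each higher degree. For the abstract group, $H_*(N,\F_2)$ is a primitively generated polynomial algebra, with one generator in degree 2 and $2^{\aleph_0}$ generators in each higher degree. In particular $Eu^2=0$ (Theorem 3).

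-- The group $H_3(N,\Z)$ is an $\F_2$-vector space of dimension $2^{\aleph_0}$ (Theorem 4).

We do not determine the rational or odd-primary homology of the abstract group $N$ in degrees $\geq 5$. We prove that it vanishes in degrees 1 to 4, and that $N$ is rationally acyclic if and only if the abstract group $W$ is (Theorem 5).\\

The use of group completion comes from \cite{sw} and \cite{li}, and the operator $1-\Phi$ is that of \cite{ms}. We give a direct construction of the infinite loop space, because we need it for truncated trees as well, in order to reach continuous cohomology. The key observation is then that $\sigma$ splits $1-\Phi$. This is a form of the infinite repetition trick of Eilenberg and Mather (\cite{ma}).

Section 1 describes $BN$ as a space of forests. Section 2 identifies its group completion and proves Theorem 1. Section 3 treats the Euler class and the cohomology ring. Section 4 contains the results on integral and rational homology.

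\section{Neretin groups and spaces of forests}

\subsection{Trees and spheromorphisms}

Fix $d\geq 2$. For $0\leq k\leq\infty$, let $T_k$ be the rooted tree of finite words of length $\leq k$ in the letters $0,\ldots,d-1$. A {\it $k$-tree} is a rooted tree isomorphic to $T_k$; it carries no planar structure. Put $W_k=Aut(T_k)$ and $W=W_\infty$. With the convention $\infty+1=\infty$, we have
$$W_{k+1}=W_k\wr\Sigma_d=W_k^d\rtimes\Sigma_d .$$
There is a truncation morphism $p:W_{k+1}\to W_k$, which is the identity if $k=\infty$.

Let $F_r$ be the forest made of $r\geq 1$ copies of $T_\infty$. An {\it expansion} of a forest of $\infty$-trees is obtained by deleting a finite set of vertices which is closed under passing to ancestors. A {\it spheromorphism} $\partial F_n\to\partial F_r$ is a homeomorphism induced by an isomorphism between expansions. One exists if and only if $n\equiv r$ mod $d-1$.

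\begin{de}
The Neretin group $N_{d,r}$ is the group of spheromorphisms of $\partial F_r$. It is topologized so that the profinite group $Aut(F_r)$ is an open subgroup.
\end{de}

Up to isomorphism, it depends only on $d$ and on $r$ mod $d-1$. The group of the $(d+1)$-regular tree is $N_{d,2}$. For $d=2$ there is a single group, denoted by $N$.\\

{\bf Notation:} The symbols $BG$, $H_*(G)$ and $H^*(G)$ refer to the abstract group $G$. The coefficients are $\Z$ unless indicated, and always carry the trivial action. For a discrete abelian group $M$, $H^*_c(G,M)$ is the cohomology of locally constant cochains. For a pointed space $X$ we write $SX=S^1\wedge X$, $QX=\Omega^\infty\Sigma^\infty X$, and $D_m(X)=(E\Sigma_m)_+\wedge_{\Sigma_m}X^{\wedge m}$. If $X$ is connected, $D_m(X)$ has no reduced homology in degrees $<m$.

\subsection{The Stein complex}

Identify each vertex of a forest with the set of ends passing through it. A {\it frame} is the image of the vertex set of some $F_n$ under a spheromorphism $\partial F_n\to\partial F_r$. It is a family of subsets of $\partial F_r$ which forms a forest under inclusion. Every forest isomorphism between two frames is induced by a unique element of $N_{d,r}$.

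Write $x\leq y$ if the frame $y$ is an expansion of $x$. Call the pair {\it elementary} if all the deleted vertices are roots of $x$. Let $E$ be the simplicial set of chains $x_0\leq\ldots\leq x_q$ such that $x_0\leq x_q$ is elementary.

\begin{lem}[following Stein \cite{ste} and Brown \cite{br}]
$E$ is contractible.
\end{lem}

Proof: Two frames have a common expansion, so the nerve of the poset of frames is contractible. This nerve is obtained from $E$ by attaching the non-elementary intervals $[x,y]$, in increasing order of the cardinality of $x\setminus y$. The nerve of $[x,y]$ is contractible, and it is attached along the union of the nerves of $[x,y)$ and $(x,y]$, which is the suspension of the nerve of $(x,y)$. It is therefore enough to contract $(x,y)$. For $z\in(x,y]$, let $z'$ be obtained from $x$ by deleting the roots of $x$ which are not in $z$. Then $z'\in(x,y)$, and the inequalities $z\geq z'\leq y'$ give a contraction. $\;\;\square$

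\subsection{The spaces $Z_k$ and their filtrations}

\begin{de}
For $0\leq k\leq\infty$, the simplicial groupoid ${\cal Z}_k$ is defined as follows.
\begin{enumerate}
\item An object of degree $q$ is a forest with finitely many components, possibly none. Each component has a label, which is a non-decreasing map $\lambda:\{0,\ldots,q\}\to\{0,1\}$ with $\lambda(0)=0$. A component with $\lambda=0$ is called resting, and is a $k$-tree. The others are called active, and are $(k+1)$-trees.
\item The morphisms are the isomorphisms preserving the labels.
\item A simplicial operator $\theta$ replaces each label $\lambda$ by $\lambda\theta$. An active component with $\lambda\theta=0$ is truncated to a $k$-tree. An active component with $\lambda\theta=1$ loses its root and becomes $d$ resting components.
\end{enumerate}
We denote by $Z_k$ the realization of its nerve.
\end{de}

Vertices are taken in a fixed, sufficiently large set. Truncation gives maps $Z_\infty\to Z_{k+1}\to Z_k$.

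Let $a$ and $b$ be the numbers of resting and active components of an object. The simplicial operators cannot increase $b$ or $a+db$, and cannot decrease $a+b$. So we have subspaces
$$Z_k(m)=\{a+b\geq m\},\qquad Z_k[n]=\{1\leq a+db\leq n\}.$$

A {\it matching} of $\{1,\ldots,n\}$ is a set of pairwise disjoint subsets of cardinality $d$. Let $L_n$ be the nerve of the poset of non-empty matchings. The nerve of the poset of all matchings is the cone on $L_n$; we denote by $\hat L_n$ its quotient by $L_n$.\\

\noindent{\bf Theorem A} (Bj\"orner-Lov\'asz-Vre\'cica-\v{Z}ivaljevi\'c \cite{blvz}; see also \cite{at}) {\it For fixed $d$, the connectivity of $L_n$ tends to infinity with $n$.}

\begin{lem}
\begin{enumerate}
\item The $b$-th quotient of the filtration of $Z_k(m)$ by the number of active components is equivalent to
$$\bigvee_{a\geq\max(0,m-b)}B(W_k\wr\Sigma_a)_+\wedge D_b\left(S^1\wedge (BW_{k+1})_+\right).$$
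\item For $m\geq 1$, $Z_k(m)/Z_k(m+1)\simeq D_m\left(Cone(p:BW_{k+1}\to BW_k)\right)$, compatibly with truncation.
\item $Z_k[n]/Z_k[n-1]$ is equivalent to the pointed homotopy orbit space of $W_k\wr\Sigma_n$ acting on $\hat L_n$ through $\Sigma_n$.
\end{enumerate}
\end{lem}

Proof: 1) An object of the quotient consists of resting trees and of an unordered family of $b$ pairs, each made of a $(k+1)$-tree and a non-constant label. The non-constant labels are the simplices of $S^1=\Delta^1/\partial\Delta^1$ other than the base point. An operator sends the object to the base point exactly when it makes some label constant. This is the stated wedge.

2) Here an object is an unordered family of $m$ labeled components. An operator sends it to the base point exactly when it makes some label equal to 1. For one component this describes the mapping cone of $p$, and for $m$ components its $m$-th extended power.

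3) The last vertex operator turns an object with $a+db=n$ into a forest of $n$ resting trees, whose automorphism group is $W_k\wr\Sigma_n$. Since $W_{k+1}=W_k\wr\Sigma_d$, the object is recovered from this forest, up to unique isomorphism, once we know which sets of $d$ components come from an active tree, and with which label. This information is a chain of matchings $\nu_0\supset\ldots\supset\nu_q=\emptyset$, where $\nu_j$ consists of the sets with $\lambda(j)=0$. An operator leads into $Z_k[n-1]$ exactly when the resulting chain ends with a non-empty matching. Otherwise it leaves the forest of $n$ trees unchanged. $\;\;\square$

\subsection{Abstract and continuous cohomology}

\begin{pr}
There is an equivalence $Z_\infty(1)\simeq\coprod_{r=1}^{d-1}BN_{d,r}$, and for every $M$,
$$\prod_{r=1}^{d-1}H^*_c(N_{d,r},M)\cong\varinjlim_{k<\infty}H^*(Z_k(1),M).$$
The comparison map from continuous to abstract cohomology is induced by the truncations $Z_\infty(1)\to Z_k(1)$.
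\end{pr}

Proof: To a simplex $x_0\leq\ldots\leq x_q$ of $E$, associate the forest $x_0$, in which a component has $\lambda(j)=1$ if its root is missing from $x_j$. This is a simplicial functor from the action groupoid of $N_{d,r}$ on $E$ to ${\cal Z}_\infty$. It is fully faithful. Its essential image consists of the non-empty forests with $a+b\equiv r$ mod $d-1$. By Lemma 1, the first assertion follows.

Give the morphism sets of ${\cal Z}_\infty$ their profinite topology. Let $H^*_c(Z_\infty(1),M)$ and $H^*_c(Z_\infty[n],M)$ denote the cohomology of the double complexes of locally constant cochains on the corresponding nerves. The functor above is a homeomorphism on morphism sets. So the $r$-th factor of $H^*_c(Z_\infty(1),M)$ is computed by the locally constant functions on the spaces $N_{d,r}^s\times E_q$. For fixed $s$, these form the cochain complex of $E$ with coefficients in the group of locally constant functions on $N_{d,r}^s$. By Lemma 1, this factor is $H^*_c(N_{d,r},M)$.

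Fix a degree $j$. Let $E[n]\subset E$ be spanned by the frames with at most $n$ components. As in Lemma 2.3, $E[n]/E[n-1]$ is a wedge of copies of $\hat L_n$. By Theorem A and Lemma 1, $E[n]$ has no reduced homology in degrees $\leq j$ when $n$ is large. The preceding argument, applied to $E[n]$, then gives
$$H^j_c(Z_\infty(1),M)\cong H^j_c(Z_\infty[n],M).$$
By Lemma 2.3 and Theorem A, we also have
$$H^j(Z_k(1),M)\cong H^j(Z_k[n],M)$$
for $n$ larger than a bound {\it independent of $k$}.

It remains to compare the right-hand sides for fixed $n$. In each simplicial degree, the groupoid defining $Z_k[n]$ has finitely many isomorphism classes, and these are the same for all $k$. Each automorphism group for $k=\infty$ is the inverse limit of the corresponding finite groups. The continuous cohomology of a profinite group is the direct limit of the cohomology of such finite quotients. So the map from the direct limit of the cochains of $Z_k[n]$ to the locally constant cochains of $Z_\infty[n]$ is a quasi-isomorphism in each simplicial degree, and hence on the total complexes. $\;\;\square$

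\section{The infinite loop space of a Neretin group}

\subsection{The group completion of $Z_k$}

\noindent{\bf Theorem B} (Barratt-Priddy-Quillen, Segal, McDuff-Segal; \cite{se}, \cite{mcse}) {\it Let ${\bf K}$ be the group completion functor from $E_\infty$-spaces to connective spectra. It commutes with finite products and with geometric realizations, and it sends $\coprod_{n\geq 0}B(G\wr\Sigma_n)$ to $\Sigma^\infty BG_+$. The natural map $Z\to\Omega^\infty{\bf K}(Z)$ induces an isomorphism $H_*(Z)[\pi_0(Z)^{-1}]\cong H_*(\Omega^\infty{\bf K}(Z))$.}\\

The map $BW_{k+1}=B(W_k\wr\Sigma_d)\to Q((BW_k)_+)$ given by Theorem B has an adjoint
$$\Phi:\Sigma^\infty (BW_{k+1})_+\longrightarrow\Sigma^\infty (BW_k)_+ .$$
Disjoint union corresponds to addition. So if a group morphism $f=(f_0,\ldots,f_{d-1})$ takes its values in $W_k^d\subset W_{k+1}$, then in homology
\begin{equation}
\Phi\circ f=f_0+\ldots+f_{d-1}.
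\end{equation}

\begin{de}
$K_k$ is the cofibre of $p-\Phi:\Sigma^\infty (BW_{k+1})_+\to\Sigma^\infty (BW_k)_+$.
\end{de}

In particular $K_0$ is the cofibre of a map from $\Sigma^\infty(B\Sigma_d)_+$ to the sphere spectrum $\Sph$.

The simplicial operators of ${\cal Z}_k$ preserve disjoint unions, so $Z_k$ is an $E_\infty$-space. By Theorem B, ${\bf K}(Z_k)$ is the realization of a simplicial spectrum which in degree $q$ is
$$\Sigma^\infty (BW_k)_+\vee\bigvee_{\lambda\neq 0}\Sigma^\infty (BW_{k+1})_+ .$$
Each non-zero label is in a unique way a degeneracy of the label $(0,1)$ of degree 1. On the summand of this label, the two faces are $p$ and $\Phi$. Hence
$${\bf K}(Z_k)\simeq K_k,$$
compatibly with truncation.

\subsection{Stability}

\noindent{\bf Theorem C} (Nakaoka; Hatcher-Wahl, \cite{hw}, Proposition 1.6) {\it For every group $G$, $H_j(G\wr\Sigma_{a+1},G\wr\Sigma_a)=0$ if $a\geq 2j+2$.}

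\begin{pr}
For all $k\leq\infty$ and $m\geq 3j+5$, the map $Z_k(m)\to\Omega^\infty K_k$ induces an isomorphism on $H_j$.
\end{pr}

Proof: Let $e\in Z_k$ be the point given by one resting tree; it generates $\pi_0(Z_k)$. Multiplication by $e$ maps $Z_k(m)$ to $Z_k(m+1)$ and respects the filtration of Lemma 2.1. We claim that its cofibre has no reduced homology in degrees $\leq i$ if $m\geq 3i+2$. The quotients with $b>i$ have no reduced homology in these degrees. If $b\leq i$, the summands of source and target correspond bijectively by $a\mapsto a+1$, and $a\geq m-b\geq 2i+2$, so Theorem C applies. This proves the claim.

Taking $i=j+1$, we find that $e:H_j(Z_k(m))\to H_j(Z_k(m+1))$ is bijective. The cone of $p$ is connected, so by Lemma 2.2 the inclusion $Z_k(m+1)\subset Z_k(m)$ is also bijective on $H_j$. Thus $e$ acts invertibly on $H_j(Z_k(m))$. Since $e^m$ maps $Z_k$ into $Z_k(m)$, we obtain
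$$H_j(Z_k(m))=H_j(Z_k(m))[e^{-1}]=H_j(Z_k)[e^{-1}]=H_j(\Omega^\infty K_k).\;\;\square$$

\subsection{The comb morphism and the splitting of $K_k$}

\begin{de}
The comb morphism $\sigma:W_k\to W_{k+1}$ is given by
$$\sigma(g)(1^j0w)=1^j0\,g(w),\qquad j\geq 0,$$
all other words being fixed. Viewing $\Sigma_d$ as the group of permutations of the first letter, we put
$$C_k=BW_{k+1}/B\sigma(W_k),\qquad X_k=BW_{k+1}/\left(B\sigma(W_k)\vee B\Sigma_d\right).$$
\end{de}

The morphism $\sigma$ is injective and commutes with truncation. It satisfies
$$\sigma(g)=(g,\,p\sigma(g),\,1,\ldots,1)\in W_k^d .$$
By (1), on homology of positive degree and with any coefficients,
\begin{equation}
(\Phi-p)\circ\sigma=1 .
\end{equation}
So $p-\Phi$ is split surjective in positive degrees. On $H_0$ it is multiplication by $1-d$. It follows that $H_0(K_k)=\Z/(d-1)\Z$, that $H_1(K_k)=0$, and that for $n\geq 1$ and any coefficients
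\begin{equation}
H_{n+1}(K_k)=Ker\left(p-\Phi:H_n(W_{k+1})\to H_n(W_k)\right).
\end{equation}

\begin{pr}
For $0\leq k\leq\infty$ there are equivalences, compatible with truncation,
$$K_k\simeq K_0\vee\Sigma^\infty SX_k,\qquad\mbox{and}\qquad K_k\simeq\Sigma^\infty SC_k\;\mbox{ if }d=2.$$
Moreover, the truncation $K_\infty\to K_k$ has a section.
\end{pr}

Proof: The maps from $K_k$ to $\Sigma^\infty SC_k$ and $\Sigma^\infty SX_k$ are the connecting map $K_k\to\Sigma^\infty S((BW_{k+1})_+)$ followed by the collapse. The map to $K_0$ is the truncation. All these spectra are connective, so it is enough to check homology. Degrees 0 and 1 were treated above.

Let $n\geq 1$. By (2), $H_n(W_{k+1})$ is the direct sum of the kernel in (3) and of the image of the injective map $\sigma$. Hence $H_{n+1}(K_k)\to H_n(C_k)$ is bijective. This gives the second equivalence. The projection $W_{k+1}\to\Sigma_d$ is trivial on $\sigma(W_k)$ and is the identity on $\Sigma_d$. Together with the collapse, it therefore gives an isomorphism
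$$H_n(C_k)\cong H_n(\Sigma_d)\oplus H_n(X_k).$$
Since $H_n(\Sigma_d)=H_{n+1}(K_0)$, this gives the first equivalence.

For finite $k$, the projection $W\to W_{k+1}$ has a section. Consider the composite
$$\Sigma^\infty SX_k\to K_k\to\Sigma^\infty S((BW_{k+1})_+)\to\Sigma^\infty S(BW_+)\to\Sigma^\infty SX_\infty ,$$
whose first arrow is the inclusion of the summand. It is a section of the truncation $\Sigma^\infty SX_\infty\to\Sigma^\infty SX_k$. $\;\;\square$

\begin{theo}
Let $d\geq 2$ and $r\geq 1$. There is an integral homology equivalence
$$BN_{d,r}\longrightarrow\Omega^\infty_0K_0\times QSX_\infty .$$
For every abelian group $M$,
$$H^*_c(N_{d,r},M)\cong\varinjlim_{k<\infty}H^*(\Omega^\infty_0K_0\times QSX_k,M),$$
and the comparison map $H^*_c(N_{d,r},M)\to H^*(N_{d,r},M)$ is injective.

For $d=2$ these statements give a homology equivalence $BN\to QSC_\infty$ and an isomorphism $H^*_c(N,M)\cong\varinjlim H^*(QSC_k,M)$.
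\end{theo}

Here $\Omega^\infty_0$ denotes the component of the base point.\\

Proof: For $k=\infty$ the cone of $p$ is contractible. By Lemma 2.2, all the inclusions $Z_\infty(m)\subset Z_\infty(1)$ are homology equivalences. By Proposition 2, so is $Z_\infty(1)\to\Omega^\infty K_\infty$.

For finite $k$, the truncation
$$Cone(BW_{k+2}\to BW_{k+1})\longrightarrow Cone(BW_{k+1}\to BW_k)$$
factors through the cone of the identity of $BW_{k+1}$, which is contractible. By Lemma 2.2, $\varinjlim_k H^*(Z_k(m),Z_k(m+1);M)=0$ for every $m\geq 1$. Hence for $m\geq 3j+5$,
$$\varinjlim_k H^j(Z_k(1),M)\cong\varinjlim_k H^j(Z_k(m),M)\cong\varinjlim_k H^j(\Omega^\infty K_k,M).$$

Now apply Proposition 1, restrict to the component of $r\in\Z/(d-1)\Z$, translate it to the base component, and use Proposition 3. The comparison map is injective because each $K_\infty\to K_k$ has a section. $\;\;\square$\\

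Remark: When $M$ is a ring, these isomorphisms respect cup products, since they are compatible with the injections into $H^*(N_{d,r},M)$.

\section{The Euler class and the cohomology ring}

\subsection{The Schur multiplier}

For $g\in W$ and a word $v$, define $g_v\in\Sigma_d$ by $g(va)=g(v)g_v(a)$. Let $c_j(g)\in\Z/2\Z$ be the sum of the signatures of the $g_v$ over the words $v$ of length $j$. Each $c_j$ is a homomorphism, and
\begin{equation}
c_0\circ\sigma=0,\qquad c_j\circ\sigma=c_0+\ldots+c_{j-1}.
\end{equation}
The next lemma is well known. We include a proof because it concerns the abstract commutator subgroup.

\begin{lem}
The map $(c_j)_{j\geq 0}:H_1(W)\to\prod_{j\geq 0}\Z/2\Z$ is an isomorphism.
\end{lem}

Proof: Put $v_j=1^{j-1}0$ for $j\geq 1$. Let $U\cong\prod_{j\geq 1}\Sigma_d$ be the subgroup of those $h$ such that $h_v=1$ unless $v$ is one of the $v_j$.

Given $g\in W$, we choose $s\in\Sigma_d$ and $h\in U$ such that $sgh$ is transitive on every level. First choose $s$ to obtain a $d$-cycle on level 1. Suppose that transitivity holds on level $j$. Then $(sgh)^{d^j}$ fixes $v_j$, and acts on its children by $u\,h_{v_j}$, where $u$ depends only on the earlier choices. Choose $h_{v_j}$ so that this is a $d$-cycle. Transitivity then holds on level $j+1$.

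All level-transitive elements $\omega$ are conjugate in $W$. Indeed, the maps $n\mapsto\omega^n(0^j)$ identify $T_\infty$ with the tree $\coprod_j\Z/d^j\Z$, and $\omega$ with the translation by 1. Applying the construction to $g$ and to the identity, we see that $H_1(\Sigma_d)\times H_1(U)\to H_1(W)$ is onto. Since $\Sigma_d$ is finite, $H_1(U)=\prod_{j\geq 1}\Z/2\Z$, and the composite with $(c_j)$ is the identity. $\;\;\square$

\begin{theo}[Schur multiplier]
For all $d\geq 2$ and $r\geq 1$, the group $N_{d,r}$ is perfect and
$$H_2(N_{d,r},\Z)=\Z/2\Z .$$
Moreover $H^2_c(N_{d,r},M)=H^2(N_{d,r},M)$ for every $M$.
\end{theo}

Proof: By Lemma 3 and (4), the image of $\sigma$ in $H_1(W)$ is the kernel of $c_0$. Hence $H_1(X_\infty)=0$, and $QSX_\infty$ is 2-connected. By Theorem 1, the map $BN_{d,r}\to\Omega^\infty_0K_0$ induces isomorphisms on $H_1$ and $H_2$. In particular every cohomology class of degree 2 comes from the stage $k=0$, and so is continuous.

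Consider $p-\Phi:\Sigma^\infty(B\Sigma_d)_+\to\Sph$ on homotopy groups. On $\pi_0$ it is multiplication by $1-d$, which is injective. On $\pi_1$ it is a map
$$\pi_1(\Sph)\oplus H_1(\Sigma_d)=(\Z/2\Z)^2\longrightarrow\pi_1(\Sph)=\Z/2\Z .$$
On the second summand $p$ vanishes, while $\Phi$ is the isomorphism $H_1(\Sigma_d)\to H_1(\Sigma_\infty)=\pi_1(\Sph)$. So the Hopf element $\eta$ lies in the image. Then so does the generator $\eta^2$ of $\pi_2(\Sph)$. The long exact sequence gives $\pi_1(K_0)=0$ and $\pi_2(K_0)=\Z/2\Z$, and we conclude by the Hurewicz theorem. $\;\;\square$

\subsection{The Euler and Virasoro classes}

Let $d=2$, and realize $N$ on the boundary of the unrooted dyadic tree ${\cal T}_2$. Let $PAut({\cal T}_2)$ be the group of permutations of the vertices which are simplicial outside a finite subtree. It is an extension of $N$ by the group of finitely supported permutations. Its quotient by the alternating subgroup is a central extension of $N$ by $\Z/2\Z$, whose class is $Gv$.\\

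\noindent{\bf Theorem D} (Kapoudjian; \cite{kap}, Theorem 3, and \cite{kap2}, see also \cite{ks}, Theorem 2.6) {\it The classes $Eu$ and $Gv$ are non-zero in $H^2(N,\F_2)$.}

\begin{co}
One has $Eu=Gv$. The corresponding extension is the universal central extension of $N$. It is defined by a locally constant cocycle, and it splits over $Aut({\cal T}_2)$.
\end{co}

Proof: By Theorem 2, $H^2(N,\F_2)=Hom(H_2(N),\F_2)$ has exactly one non-zero element. This element is continuous. It is an isomorphism $H_2(N)\to\F_2$, so it classifies the universal central extension. The inclusion $Aut({\cal T}_2)\subset PAut({\cal T}_2)$ gives the splitting. $\;\;\square$

\subsection{The mod 2 cohomology in all degrees}

For any $d$, define $\mu:W\times W\to W$ by $\mu(g,h)=(g,h,1,\ldots,1)$. Let $y'$ and $y''$ be homology classes of positive degree. Then (1) and (2) give
\begin{equation}
\Phi y=0\quad\mbox{and}\quad\Phi(y+\sigma y)=y+\sigma y,\qquad\mbox{where }y=\mu(y'\times y'').
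\end{equation}

\begin{lem}
Let $n\geq 2$. The dimension of $H_{n+1}(K_k,\F_2)$ is $2^{\aleph_0}$ if $k=\infty$, and is at least $k-1$ if $k$ is finite.
\end{lem}

Proof: Let $y'\in H_1(W,\F_2)$ be the class of an element $g$. Let $y''$ be the image of the generator of $H_{n-1}(\Z/2\Z,\F_2)$ under the morphism given by a transposition of $\Sigma_d\subset W$. By (3) and (5), $z_g=y+\sigma y$ belongs to $H_{n+1}(K_\infty,\F_2)$. We evaluate $c_1^{n-1}c_j$ on it, for $j\geq 2$.

We have $\mu^*\sigma^*c_1=\mu^*c_0=0$, so $\sigma y$ contributes nothing. The class $y$ comes from $\Z\times\Z/2\Z$, whose cohomology is $\F_2[\alpha,\beta]/(\alpha^2)$. There $c_1$ restricts to $c_0(g)\alpha+\beta$, and $c_j$ restricts to $c_{j-1}(g)\alpha$. Therefore
$$\langle c_1^{n-1}c_j,\,z_g\rangle=c_{j-1}(g).$$
These values can be prescribed arbitrarily, so there are $2^{\aleph_0}$ distinct classes $z_g$. The upper bound holds because $W$ has cardinality $2^{\aleph_0}$. For finite $k$, the classes $c_1^{n-1}c_j$ with $2\leq j\leq k$ come from $W_{k+1}$. By the same formula they are linearly independent on $H_{n+1}(K_k,\F_2)$. $\;\;\square$\\

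We write Dyer-Lashof operations with lower indices, so that $Q_iy$ has degree $2\deg y+i$.\\

\noindent{\bf Theorem E} (Kudo-Araki, Dyer-Lashof; \cite{clm}, Part I) {\it For a connected space $X$, the algebra $H_*(QX,\F_2)$ is polynomial on the classes $Q_{i_1}\ldots Q_{i_s}y$, where $s\geq 0$, $1\leq i_1\leq\ldots\leq i_s$, and $y$ runs through a homogeneous basis of $\tilde H_*(X,\F_2)$. The operations $Q_i$ send primitive classes to primitive classes.}

\begin{theo}[Mod 2 cohomology of $N$]
Let $d=2$.
\begin{enumerate}
\item With the product given by Theorem 1, the Hopf algebra $H_*(N,\F_2)$ is polynomial on primitive generators. There is one generator of degree 2, there are $2^{\aleph_0}$ in each degree $\geq 3$, and there are no others.
\item In the dual algebra $H^*(N,\F_2)$, every class of positive degree has square zero. In particular $Eu^2=0$.
\item The subalgebra $H^*_c(N,\F_2)$ is an exterior algebra. Its generators are $Eu$ and a countably infinite family in each degree $\geq 3$. It equals $H^*(N,\F_2)$ in degrees $\leq 2$, and in no higher degree.
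\end{enumerate}
\end{theo}

Proof: 1) Apply Theorem E to $SC_\infty$. The reduced homology of a suspension is primitive, so all the generators are primitive. They are counted by Theorem 2, Proposition 3 and Lemma 4.

2) Let $z=z_1\ldots z_s$ be a product of $s\geq 1$ primitive classes. Its coproduct is $\sum_I z_I\otimes z_{I^c}$, where $I$ runs through the subsets of $\{1,\ldots,s\}$. In the value of $u\otimes u$ on this sum, the terms $I$ and $I^c$ cancel. Such products span the homology in positive degrees, so $u^2=0$.

3) For finite $k$, $H_*(QSC_k,\F_2)$ is of finite type and polynomial on primitive generators. Its dual is a tensor product of divided power algebras. It is thus the exterior algebra on the classes dual to the $2^i$-th powers of the generators, $i\geq 0$.

By Proposition 3, $H_*(C_{k+1},\F_2)\to H_*(C_k,\F_2)$ is onto. Choose the bases inductively, each made of lifts of the preceding basis and of a basis of the kernel. The maps of the direct system in Theorem 1 are then inclusions of sets of exterior generators, so the limit is exterior. The generators are counted by Theorem 2 and Lemma 4. Finally, in degrees $\geq 3$ the continuous cohomology is countable and the abstract cohomology is not. $\;\;\square$\\

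Remark: The continuous generators can be listed stage by stage. Let $P_k(u)$ be the mod 2 Poincar\'e series of $W_k$. The classical formula for a wreath product with $\Sigma_2$ gives
$$P_0=1,\qquad P_{k+1}(u)=\frac{P_k(u)^2+P_k(u^2)}{2}+\frac{u}{1-u}P_k(u^2).$$
By (2), the basis of $\tilde H_*(SC_k,\F_2)$ to be used in Theorem E has generating series $u\,(P_{k+1}(u)-P_k(u))$.

\section{Further results}

In this section we study the operator $\Phi$ on the homology of the abstract group $W$.

\subsection{A staircase in the tree}

An {\it antichain} is a set $A$ of words, none of which is a prefix of another. Let $\Delta_A:W\to W$ be the morphism such that $\Delta_A(g)(vw)=v\,g(w)$ for $v\in A$, the other words being fixed. Put $t=\Delta_{\{0\}}$. By (1), $\Phi t=1$ in positive degrees.

A homology class $z$ of $W$, with any coefficients, is {\it primitive} if its image under the diagonal $W\to W\times W$ is the sum of its images under the two inclusions. We use two facts.\\

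{\bf Fact 1:} If an antichain is a disjoint union $A\sqcup A'$ and $z$ is primitive, then $\Delta_{A\sqcup A'}z=\Delta_Az+\Delta_{A'}z$. Indeed, $\Delta_{A\sqcup A'}$ is the diagonal followed by the morphism $(g,h)\mapsto\Delta_A(g)\Delta_{A'}(h)$.\\

{\bf Fact 2:} For $\gamma\in W$, the morphisms $\Delta_A$ and $\Delta_{\gamma A}$ agree in homology. Indeed, after modifying $\gamma$ below the vertices of $A$, we may assume that $\gamma(vw)=\gamma(v)w$ for $v\in A$. Then $\gamma$ conjugates one morphism into the other.

\begin{lem}
A primitive class $z$ such that $tz=z$ is zero.
\end{lem}

Proof: Identify $T_\infty$ with the tree whose vertices of level $n$ are the cosets of $d^{\lceil n/2\rceil}\Z\times d^{\lfloor n/2\rfloor}\Z$ in $\Z^2$. The translations of $\Z^2$ become elements of $W$.

Let $\xi_0=(1,1),\xi_1,\xi_2,\ldots$ be the lattice path with unit steps which climbs the successive stairs
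$$(d^m,d^m)\longrightarrow(d^{m+1},d^m)\longrightarrow(d^{m+1},d^{m+1}),\qquad m\geq 0.$$
Suppose that $\xi_j$ lies on stair $m$. We claim that no other point of the path is congruent to it modulo $d^{m+2}$. The stairs of index $\leq m+1$ lie in the square $[1,d^{m+2}]^2$, whose points are pairwise incongruent. Every point of a later stair has a coordinate divisible by $d^{m+2}$, and $\xi_j$ has none. This proves the claim.

The coordinates of $\xi_j$ have sum $j+2\geq 2d^m$, so $j+4\geq 2m+4$. By the claim, the coset $v_j$ of level $j+4$ containing $\xi_j$ contains no other point of the path. Hence $A=\{v_j,\;j\geq 0\}$ is an antichain.

Let $v'_j$ be the child of $v_j$ containing $\xi_j$, and put $A'=\{v'_j,\;j\geq 0\}$. An element of $W$ carries $\{v0,\;v\in A\}$ onto $A'$, so $\Delta_At=\Delta_{A'}$ in homology by Fact 2. The translation by $\xi_{j+1}-\xi_j$ carries $v'_j$ to $v_{j+1}$, and only two translations occur. Splitting $A'$ into two parts accordingly, Facts 1 and 2 give
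$$\Delta_A\,tz=\Delta_{A'}z=\Delta_{A\setminus\{v_0\}}z=\Delta_Az-t^4z .$$
If $tz=z$, it follows that $z=t^4z=0$. $\;\;\square$

\subsection{The third homology group}

\begin{theo}
For $d=2$, the group $H_3(N,\Z)$ is an $\F_2$-vector space of dimension $2^{\aleph_0}$.
\end{theo}

Proof: The space $QSC_\infty$ has a filtration with quotients $D_m(SC_\infty)$, $m\geq 1$, which splits in homology (\cite{clm}). For $m\geq 2$ these quotients have no reduced homology below degree 4. By Theorem 1 and (3), $H_3(N)$ is therefore the kernel of $1-\Phi$ on $H_2(W)$.

Consider the spectral sequence of $W=W^2\rtimes\Sigma_2$. We have $H_2(\Sigma_2)=0$, and $H_1(\Sigma_2,H_1(W^2))=0$ because the module is induced. So $H_2(W^2)\to H_2(W)$ is onto. The two factors are conjugate, so every $z\in H_2(W)$ can be written
$$z=tu+y,\qquad u\in H_2(W),\quad y\in\mu(H_1(W)\otimes H_1(W)).$$
By (5), $\Phi z=u$. By Lemma 3, $2y=0$. If $\Phi z=z$, we conclude that $t(2z)=2z$.

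The failure of $z$ to be primitive lies in $H_1(W)\otimes H_1(W)$, which is killed by 2. So $2z$ is primitive, and Lemma 5 gives $2z=0$. The dimension follows from Theorems 2 and 3 and the universal coefficient formula. $\;\;\square$

\subsection{Homology away from $d!$}

\begin{theo}
Let $R$ be $\Z[1/d!]$ or $\Q$, and let $n\geq 2$ be such that $H_j(W,R)=0$ for $0<j<n$.
\begin{enumerate}
\item $H_j(N_{d,r},R)=0$ for $0<j\leq 2n$.
\item If $R=\Q$ and $H_n(W,\Q)\neq 0$, then $H_{2n+1}(N_{d,r},\Q)\neq 0$.
\end{enumerate}
In particular $H_j(N_{d,r},\Z[1/d!])=0$ for $1\leq j\leq 4$, and $N_{d,r}$ is $\Q$-acyclic if and only if $W$ is.
\end{theo}

Proof: The last sentence follows from 1) and 2), since $n=2$ is always allowed by Lemma 3.

1) Let $0<j<2n$. By the K\"unneth formula, every class in $H_j(W,R)$ is primitive, and $H_j(W^d,R)=H_j(W,R)^d$. The latter group maps onto $H_j(W,R)$, because the index $d!$ is invertible. The $d$ factors are conjugate, so $t$ is onto. Hence $t$ and $\Phi$ are mutually inverse in degree $j$, and $1-\Phi$ is injective by Lemma 5.

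Since $d-1$ is invertible in $R$, (3) shows that $H_j(K_\infty,R)=0$ for $j\leq 2n$. The Hurewicz theorem with coefficients in $R$, applied to $K_\infty$ and then to $\Omega^\infty_0K_\infty$, gives 1). It also shows that $H_{2n+1}(N_{d,r},R)$ is the kernel of $1-\Phi$ on $H_{2n}(W,R)$.

2) Put $P=H_n(W,\Q)$. We first show that $P$ is uncountable. Fix $z\neq 0$ in $P$. For $J\subset\N$ let $f(J)=\Delta_{\{1^j0,\;j\in J\}}z$. Fix cycles of the bar complex representing $z$ and a class $z'$. The equality $f(J)=z'$ is witnessed by a bounding chain. Once the number of terms and the coefficients of that chain are prescribed, its existence is a closed condition on $J\in\{0,1\}^{\N}$, because $W$ is compact. So each fibre of $f$ is a countable union of closed sets. If $P$ were countable, Baire's theorem would give a fibre with non-empty interior. We would then have $f(J\cup\{j\})=f(J)$ for some $J$ and some $j\notin J$. By Facts 1 and 2 this means $t^{j+1}z=0$, contrary to the injectivity of $t$.

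Now suppose that $1-\Phi$ is injective on $H_{2n}(W,\Q)$. By (5), $\sigma y=-y$ for $y=\mu(y'\times y'')$ and all $y',y''\in P$. The component in $P\otimes P$ of the coproduct of $y$ is $ty'\otimes ty''+(-1)^nty''\otimes ty'$. Since $t$ is onto, $\sigma\otimes\sigma$ acts by $-1$ on all tensors
$$u\otimes v+(-1)^nv\otimes u,\qquad u,v\in P.$$
If $n$ is even, this gives $\sigma u\otimes\sigma u=-u\otimes u$, which is impossible over $\Q$ for $u\neq 0$. If $n$ is odd, $\sigma$ preserves every plane of $P$. As $\dim P\geq 3$, it preserves every line. It is then a rational scalar of square $-1$, which is again impossible. $\;\;\square$

\section{Concluding remarks}

Theorem 1 plays for $N$ the role of the theorem of Mather and Thurston for diffeomorphism groups (\cite{th}), and of the theorem of Ghys and Sergiescu for Thompson's group $T$ (\cite{gs}). It also shows where the analogy with the circle ends. On $T$, the Euler class and the discrete Godbillon-Vey class are independent, and all powers of the Euler class are non-zero. On $N$ the two classes coincide and have square zero.

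One question remains open here: whether the abstract group $N$ has trivial homology with coefficients in $\Z[1/2]$, or even in $\Q$. Rational acyclicity is quoted in \cite{kap}, \S5. We have not used that statement, and we have been unable to prove or to disprove it. By Theorem 5 it is equivalent to the rational acyclicity of the abstract group $W$. The latter is not a formal consequence of profiniteness, since the second rational homology of the group of 2-adic integers is non-zero. The first case to decide is $H_2(W,\Q)$, which vanishes if and only if $H_5(N,\Q)$ does.

\end{document}
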